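\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ez}{\mathbf e}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Entropy rigidity and partial hyperbolicity]{Entropy rigidity for partially hyperbolic diffeomorphisms with one-dimensional center}
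\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all smooth partially hyperbolic diffeomorphisms of closed $3$-manifolds whose unique measure of maximal entropy is a smooth volume. Up to finite covers and iterates, they are time-$t$ maps of algebraic Anosov flows, rotation extensions of linear Anosov maps of $\T^2$, or, in $C^1$ coordinates, deformations of a linear Anosov map of $\T^3$ along its stable planes. Nothing is assumed about the manifold, the isotopy class, accessibility or dynamical coherence.

In any dimension, for accessible partially hyperbolic diffeomorphisms with one-dimensional center, a fully supported ergodic measure of maximal entropy is SRB if and only if the logarithm of its unstable Jacobian is continuously cohomologous to the topological entropy. The center exponent is allowed to vanish.
\end{abstract}
\maketitle

\section{Introduction}

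The {\bf metric entropy} of an ergodic measure $\mu$ of a $C^2$ diffeomorphism $f$ has two upper bounds,
\begin{equation}\label{two.bounds}
h_\mu(f)\le\sum_{\lambda_i(\mu)>0}\lambda_i(\mu)\qquad\text{and}\qquad h_\mu(f)\le h_{top}(f),
\end{equation}
where the $\lambda_i(\mu)$ are the Lyapunov exponents. Equality in the first one characterizes {\bf SRB measures}, which include smooth invariant volumes. Equality in the second one defines {\bf measures of maximal entropy} ({\bf m.m.e.}).

\begin{question}\label{main.question}
For which systems does one measure attain both bounds in \eqref{two.bounds}?
\end{question}

A. Katok conjectured that, among geodesic flows in negative curvature, only the locally symmetric ones have this property, and he proved it for surfaces \cite{K}. A proof in higher dimensions has been announced in \cite{O}. Foulon \cite{Fo} treated contact Anosov flows in dimension three, and De Simoi, Leguil, Vinhage and Yang \cite{DLVY} all volume preserving Anosov flows in that dimension.

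Micena, Moore, J. Rodriguez Hertz and Ures \cite{MMRU} brought the question to partially hyperbolic diffeomorphisms. For those isotopic to a linear Anosov map of $\T^3$, they showed that the m.m.e.\ is SRB exactly when the periodic orbits in its support have the unstable Jacobian of the linear map. They also obtained non-Anosov examples by deforming a linear map along its stable planes. They left open the case of general partially hyperbolic diffeomorphisms of $3$-manifolds, as well as that of higher dimensions.

We solve the three-dimensional problem for smooth volumes. An Anosov flow is {\bf algebraic} if, up to finite covers and a constant change of speed, it is the suspension of a linear Anosov map of $\T^2$ or the geodesic flow of a hyperbolic surface. A {\bf rotation extension} is an automorphism of a principal circle bundle.

\begin{maintheo}[Entropy rigidity in dimension three]
Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of a closed connected $3$-manifold, preserving a smooth volume $m$. Then $m$ is the unique measure of maximal entropy if and only if $m$ is ergodic and some iterate $f^n$, $n\in\Z\setminus\{0\}$, has a lift to a finite cover that is
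\begin{enumerate}
\item $C^\infty$ conjugate to the time-$t$ map of an algebraic Anosov flow; or
\item $C^\infty$ conjugate to a rotation extension of a linear Anosov map of $\T^2$; or
\item $C^1$ conjugate to a map $x\mapsto Ax+\psi(x)$ of $\T^3$, where $A$ is a hyperbolic automorphism with two-dimensional stable space $E^s_A$ and $\psi:\T^3\to E^s_A$.
\end{enumerate}
\end{maintheo}

So the deformations along stable planes found in \cite{MMRU} account for all the examples with non-zero center exponent. Also, the manifold must be finitely covered by a torus bundle or a circle bundle. In particular there is no example on a hyperbolic $3$-manifold.

\subsection*{Organization of the paper}

Section \ref{preliminaries} collects background. Section \ref{section.A} states two results that hold in every dimension, and proves the first. Theorem \ref{thmA} answers Question \ref{main.question} for fully supported measures of accessible diffeomorphisms with one-dimensional center, conservative or not. Theorem \ref{thmB}, proved in Section \ref{section.B}, describes what happens when the unique m.m.e.\ is a volume. The Main Theorem is deduced from it in Section \ref{section.main}.

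The results closest to Theorem \ref{thmA} depend on Margulis measures along unstable leaves. Gomes and Santiago \cite{GS} obtain constant unstable periodic data for $u$-Gibbs measures that admit such measures. Buzzi, Shi, F. Yang and J. Yang \cite{BSYY} construct Margulis measures on a class of expanding foliations and prove rigidity results, one of them for conservative diffeomorphisms of $3$-nilmanifolds whose m.m.e.\ is the volume. Other constructions in particular classes are in \cite{BFT,H}; see also \cite{Z} on unstable volume growth. Our main new tool is Proposition \ref{comparison}. It produces Margulis measures without a center foliation, a semiconjugacy, or any bound on the growth of center curves.

The smooth classifications in \cite{CPH,AM,LXZ} assume some regularity of the invariant bundles, and \cite{AVW} assumes absolute continuity of the center foliation. Here the only hypothesis concerns entropy. We do not use the topological classification of Fenley and Potrie \cite{FP}.

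Two limitations should be noted. In case (3) we only prove that the conjugacy is $C^1$. Also, the volume can be one of several measures of maximal entropy. For accessible diffeomorphisms Theorem \ref{thmA} still applies in that situation, but we do not classify them; see Question \ref{question}.

\section{Preliminaries}\label{preliminaries}

Throughout, $M$ is a closed connected manifold and $f$ is a $C^2$ {\bf partially hyperbolic} diffeomorphism. That is, there is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles such that, for a suitable metric, $Df$ contracts $E^s$, expands $E^u$, and at each point stretches the three bundles by strictly increasing amounts. We always assume $\dim E^c=1$. The leaves tangent to $E^s$ and $E^u$ are $W^s(x)$ and $W^u(x)$, and $W^\sigma_r(x)$ is the ball of radius $r$ in the leaf.

\begin{notation}
We write $k=\dim E^u$ and $h=h_{top}(f)$. The measure $m$ is a probability with smooth positive density; it is invariant only when we say so. For $\sigma=s,c,u$ put
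\[
J^\sigma_n=|\det Df^n|_{E^\sigma}|,\qquad J^{cu}_n=J^c_nJ^u_n,\qquad J^\sigma=J^\sigma_1,\qquad \lambda^c(\mu)=\int\log J^c\,d\mu .
\]
Given an ergodic measure $\mu$, we set $J^+=J^u$ if $\lambda^c(\mu)\le0$, and $J^+=J^{cu}$ otherwise. The letters $C,c$ denote positive constants independent of $n$ and of the points involved, and $\asymp$ means equality up to such constants.
\end{notation}

The functions $\log J^\sigma$ are H\"older, so
\begin{equation}\label{distortion}
J^\sigma_n(y)\le C_R\,J^\sigma_n(x)\qquad\text{for }y\in W^s_R(x),\ n\ge0 .
\end{equation}
Both strong foliations are {\bf absolutely continuous}: in a foliation box, the conditional measures of $m$ and the holonomies between uniformly transverse $C^1$ transversals have densities bounded above and below (see \cite{BW}). Hence, for small $r'\le r$ and any measurable $g\ge0$,
\begin{equation}\label{fubini}
c\int_{B(p,r'/2)}g\,dm\le\int_{B(p,r')}\Big(\int_{W^u_r(x)}g\,d\vol\Big)dm(x)\le C\int_{B(p,2r)}g\,dm ,
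\end{equation}
where $\vol$ is the leaf volume and the constants depend on $r$ and $r'$.

A measure is {\bf SRB} if its conditional measures on Pesin unstable manifolds are absolutely continuous. If $\lambda^c(\mu)\le0$, these manifolds are the leaves $W^u(x)$.

\begin{theorem}[Ledrappier--Strelcyn \cite{LS}, Ledrappier--Young \cite{LY}]\label{LY}
An ergodic measure $\mu$ is SRB if and only if $h_\mu(f)=\int\log J^+d\mu$, and in that case its conditional densities are positive.

For any ergodic $\mu$ with $\lambda^c(\mu)\le0$ there is a measurable partition $\xi$, refined by $f^{-1}\xi$, whose atoms are subsets of unstable leaves of uniformly bounded diameter. For almost every $x$, each bounded subset of $W^u(x)$ lies in $(f^n\xi)(x)$ for large $n$. Moreover
\[
h_\mu(f)=-\int\log\mu^\xi_x\big((f^{-1}\xi)(x)\big)\,d\mu(x).
\]
If such a $\mu$ is SRB, the density of the conditional measure $\mu_x^\xi$ is proportional to
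\[
y\mapsto\Delta(x,y)=\prod_{j\ge1}\frac{J^u(f^{-j}x)}{J^u(f^{-j}y)} .
\]
\end{theorem}

The whole paper turns on the two sequences
\[
a_n=\int J^u_n\,dm,\qquad b_n=\int J^{cu}_n\,dm .
\]
Since $|\det Df^n|\asymp J^s_nJ^c_nJ^u_n$, a change of variables gives
\begin{equation}\label{duality}
\int_{f^nE}|\det Df^{-n}|_{E^s}|\,dm\asymp\int_EJ^{cu}_n\,dm,\qquad
\int|\det Df^{-n}|_{E^s\oplus E^c}|\,dm\asymp a_n .
\end{equation}
So replacing $f$ by $f^{-1}$ exchanges $a_n$ and $b_n$, up to constants.

\begin{lemma}\label{counting}
Let $E_n$ be Borel sets, and let $v_n$ be one of the following:
\[
\vol(f^nE_n),\ \text{with $E_n$ in a small unstable disc};\qquad \int_{E_n}J^u_n\,dm;\qquad\int_{E_n}J^{cu}_n\,dm .
\]
Suppose $v=\limsup\frac1n\log v_n>0$. Then some invariant measure of entropy at least $v$ is a limit of convex combinations of the measures $\frac1n\sum_{j<n}\delta_{f^jx}$, $x\in E_n$. In particular $a_n$ and $b_n$ have exponential growth rate at most $h$.
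\end{lemma}

\begin{proof}
In the first case, fix a small $r$ and take a maximal $r$-separated subset of $f^nE_n$ for the leaf distance. It has at least $cv_n$ points. The preimages of two of them are at leaf distance between $r$ and $Cr$ at some time in $[0,n]$. So the preimages form an $(n+1,r/2)$-separated set. Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa} yields the measure. The second case reduces to the first by \eqref{fubini}. The third is the second for $f^{-1}$, by \eqref{duality}.
\end{proof}

\begin{definition}
A set is {\bf $su$-saturated} if it is a union of stable leaves and a union of unstable leaves. We call $f$ {\bf accessible} if $M$ is the only non-empty $su$-saturated set, and {\bf $su$-minimal} if $M$ is the only non-empty closed invariant one.
\end{definition}

We need two facts about the equation $\psi=\Phi-\Phi\circ f$, with $\psi$ H\"older. The first is the usual Liv\v sic argument. Suppose $\Phi$ is a measurable solution for an ergodic measure. Then there is an invariant set $\Omega$ of full measure such that
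\begin{equation}\label{hopf}
\Phi(y)-\Phi(x)=\sum_{j\ge0}\big(\psi(f^jy)-\psi(f^jx)\big)
\end{equation}
whenever the forward orbits of $x,y\in\Omega$ approach each other exponentially fast. The analogous formula holds for backward orbits. To see this, take a compact set of measure greater than $1/2$ on which $\Phi$ is continuous, and use the times at which both orbits lie in it.

The second fact combines the oscillation argument of Gottschalk and Hedlund with the use of \eqref{hopf} along $su$-paths, as in \cite{KK,Wi}.

\begin{lemma}\label{livsic}
Suppose $f$ is $su$-minimal and has a fully supported ergodic measure. Let $\Phi$ solve $\psi=\Phi-\Phi\circ f$ on a dense invariant set. If $\Phi$ has zero oscillation at some point $x_0\in M$, then the equation has a continuous solution on $M$.
\end{lemma}

\begin{proof}
The oscillation of $\Phi$ is an upper semicontinuous invariant function on $M$. Let $R$ be its zero set, and define $\bar\Phi$ on $R$ as the limit of $\Phi$. It is a continuous solution on $R$. The set $R$ contains the dense sets $R^+$ and $R^-$ of points whose forward, respectively backward, orbit accumulates on $x_0$.

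The set $R^+$ is a union of stable leaves. Using times at which the orbit approaches $x_0$, we see that $\bar\Phi$ satisfies \eqref{hopf} on these leaves. Let $o(x)\in[0,\infty]$ be the oscillation of $\bar\Phi$ at $x\in M$. It can be computed on $R^+$ alone, or on $R^-$ alone. If $y\in W^s(x)$, there is a homeomorphism between neighborhoods of $x$ and $y$ that moves points a bounded distance along stable leaves. By \eqref{hopf} it changes $\bar\Phi|_{R^+}$ by a continuous function, so $o(x)=o(y)$. The same holds along unstable leaves. For each $\eps>0$ the set $\{o\ge\eps\}$ is thus closed, invariant and $su$-saturated. It misses $x_0$, so it is empty.
\end{proof}

\section{Rigidity results in any dimension}\label{section.A}

We write $\psi\sim\psi'$ if $\psi-\psi'=\Phi-\Phi\circ f$ for a continuous function $\Phi$.

\begin{maintheorem}[SRB rigidity]\label{thmA}
Let $f$ be an accessible $C^2$ partially hyperbolic diffeomorphism with one-dimensional center, and let $\mu$ be a fully supported ergodic m.m.e. Then $\mu$ is SRB if and only if
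\begin{equation}\label{cohomological}
\log J^+\sim h_{top}(f).
\end{equation}
If $\mu$ is a smooth volume, accessibility can be replaced by $su$-minimality.
\end{maintheorem}

\begin{maintheorem}[Isometric center or closed form]\label{thmB}
Let $f$ be a $C^2$ partially hyperbolic diffeomorphism with one-dimensional center whose unique m.m.e.\ is a smooth volume $m$. Replacing $f$ by $f^{-1}$ if necessary, one of the following holds.
\begin{enumerate}
\item $\lambda^c(m)=0$, and $\log J^u\sim h$, $\log J^c\sim0$, $\log J^s\sim-h$.
\item $\lambda^c(m)<0$, $\limsup\frac1n\log b_n<h$, and there is a continuous closed $k$-form $\alpha$ with kernel $E^s\oplus E^c$ such that $f^*\alpha=e^h\alpha$.
\end{enumerate}
\end{maintheorem}

In (2), closed is meant in the sense of distributions. The form takes values in the orientation bundle of $E^u$. It is an ordinary form when $E^u$ has an invariant orientation.

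Condition \eqref{cohomological} fixes the average of $\log J^+$ on every periodic orbit, as in \cite[Theorem A]{MMRU}. It remains meaningful when there are no periodic orbits. Its sufficiency is immediate from Theorem \ref{LY}. Accessible conservative diffeomorphisms with one-dimensional center are ergodic \cite{BW,RHU08}, so Theorem \ref{thmA} for $f$ and $f^{-1}$ gives the following.

\begin{cor}\label{cor.conservative}
Let $f$ be accessible and preserve $m$. Then $h_m(f)=h_{top}(f)$ if and only if $\log J^u\sim h$ or $\log J^s\sim-h$. If this is so and $\lambda^c(m)=0$, both relations hold and $\log J^c\sim0$.
\end{cor}

\subsection{Strategy for the necessity in Theorem \ref{thmA}}

The main case is $\lambda^c(\mu)\le0$. We look for {\bf Margulis measures}: measures on unstable leaves that $f$ multiplies by $e^h$. They will be limits of normalized sums of the volumes $\vol(f^n\,\cdot\,)$, in the manner of Patterson \cite{P}. If the limit is not zero on $\mu$-typical leaves, Ledrappier's convexity argument \cite{L} identifies it with the conditional measures of $\mu$. When $\mu$ is SRB, the logarithm of its density solves \eqref{cohomological}.

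The difficulty is that nearby leaves could grow at different rates, so that the limit misses the typical ones. Stokes' theorem shows that the discrepancy at time $n$ is at most $Cb_n$. This is enough when $b_n$ is, on average, not much larger than $a_n$. In the opposite case the discrepancy is negligible for $f^{-1}$, by \eqref{duality}, and we will see that this forces $b_n\le Ce^{hn}$.

\subsection{Comparing nearby unstable leaves}\label{subsection.stokes}

Fix a smooth $k$-form $\eta$, with values in the orientation bundle of $E^u$, that is positive on $E^u$. In any chart, $f^{n*}\eta$ is an ordinary $C^1$ form. From now on we use $\eta$ to measure volume in unstable leaves; this changes $\log J^u$ by a H\"older coboundary. Then $f^{n*}\eta=J^u_n\,\eta$ on $E^u$, and domination gives
\begin{equation}\label{forms}
\|f^{n*}\eta\|\le CJ^u_n,\qquad\|f^{n*}d\eta\|\le CJ^{cu}_n\qquad(n\ge0).
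\end{equation}

Fix a small $\eps>0$. A {\bf box} of size $r$ is a chart with coordinates $(u,z,s)\in\R^k\times\R\times\R^{\dim E^s}$, each of norm less than $10r$, in which $E^u,E^c,E^s$ have slope less than $\eps$ over the three factors. For small $r$, every point is the center of a box, with uniform bounds on the chart. Let $Q$ be the part where the three norms are less than $r$, and let $\ez$ be the unit vector of the $z$-axis. For a set $D$ in the box, $W^s_{loc}(D)$ is the union of the stable plaques over $\{|s|\le5r\}$ that meet $D$.

A {\bf graph} is the graph of a $C^1$ map $g$ from $\{|u|\le r\}$ to the $(z,s)$-space with $|g|\le3r$ and $\|Dg\|\le10\eps$. Each $x\in Q$ lies on a graph $W_x\subset W^u(x)$, whose defining map $g_x$ depends continuously on $x$ in the $C^1$ topology. If $\eps$ is small, \eqref{forms} shows that all the forms $f^{n*}\eta$ are positive on all graphs. A graph $G_1$ is {\bf above} $G_0$ if $g_1(u)-g_0(u)$ lies in the cone $\{|s|\le\eps z\}$ for every $u$.

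\begin{lemma}\label{stokes}
Let $G_1$ be above $G_0$, and let $D$ be the union of the segments joining $(u,g_0(u))$ to $(u,g_1(u))$. Let $\chi(u)$ be a $C^1$ function such that $\chi\cdot(g_1-g_0)=0$ for $|u|=r$. Then
\[
\Big|\int_{G_1}\chi\,f^{n*}\eta-\int_{G_0}\chi\,f^{n*}\eta\Big|\le C\int_{W^s_{loc}(D)}\big(\|\chi\|_\infty J^{cu}_n+\|d\chi\|_\infty J^u_n\big)\,dm ,
\]
where $C$ depends on the size of the box but not on the graphs.
\end{lemma}

\begin{proof}
By Stokes' theorem the left side is $|\int_Dd(\chi f^{n*}\eta)|$. By \eqref{forms}, this is at most a constant times the integral over $D$ of the integrand on the right. Where $g_0\ne g_1$, the set $D$ is a $C^1$ manifold of dimension $k+1$. Its tangent spaces and its chords have slope $O(\eps)$ over the $(u,z)$-space. So it is uniformly transverse to $E^s$ and meets each stable plaque at most once. Now use \eqref{distortion} and the absolute continuity of the stable foliation.
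\end{proof}

The hypothesis $\dim E^c=1$ is what makes $D$ a full transversal. From now on, $\chi(u)$ is a bump function supported in $\{|u|<r\}$, equal to $1$ on $\{|u|\le r/2\}$, with $0\le\chi\le1$ and $\|d\chi\|\le3/r$.

\begin{proposition}\label{comparison}
For every $r>0$ there are $r'\in(0,r)$ and $C>0$ such that, if $d(x,y)<r'$,
\begin{equation}\label{harnack}
\vol f^n(W^u_{r'}(x))\le\vol f^n(W^u_r(y))+Cb_n\qquad(n\ge0).
\end{equation}
Consequently, for every $R>0$,
\begin{equation}\label{sobolev}
\sup_{x\in M}\ \vol f^n(W^u_R(x))\le C_R\,(a_n+b_n).
\end{equation}
\end{proposition}

\begin{proof}
Take a box centered at $y$, of size $r_0$ so small that $W_y\subset W^u_r(y)$. Let $G$ and $G'$ be defined by the maps
\[
g_y+\chi\cdot(g_x-g_y)\qquad\text{and}\qquad g_y+\eps r_0\chi\,\ez .
\]
If $r'$ is small, both are graphs, $G$ contains $W^u_{r'}(x)$, and $G'$ is above both $G$ and $W_y$. The three graphs have the same boundary. Apply Lemma \ref{stokes} twice, with the constant function $1$. Since $f^{n*}\eta$ is positive on $G$,
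\[
\vol f^n(W^u_{r'}(x))\le\int_Gf^{n*}\eta\le\int_{W_y}f^{n*}\eta+Cb_n .
\]
This proves \eqref{harnack}. Averaging over $y\in B(x,r')$ and using \eqref{fubini} gives \eqref{sobolev} for $R=r'$. A larger disc is covered by boundedly many such discs.
\end{proof}

\subsection{Margulis measures}

By Lemma \ref{counting}, the following series converge for $\delta>0$:
\[
A_\delta=\sum_{n\ge0}e^{-(h+\delta)n}a_n,\qquad B_\delta=\sum_{n\ge0}e^{-(h+\delta)n}b_n,\qquad Z_\delta=A_\delta+B_\delta .
\]
Put
\[
R_\delta=\frac1{Z_\delta}\sum_{n\ge0}e^{-(h+\delta)n}J^u_n,\qquad R'_\delta=\frac1{Z_\delta}\sum_{n\ge0}e^{-(h+\delta)n}J^{cu}_n .
\]
On each unstable leaf consider the measure $\tau_\delta=R_\delta\vol$. By \eqref{sobolev} and the definition,
\begin{equation}\label{scaling}
\tau_\delta(W^u_R(x))\le C_R,\qquad\tau_\delta(fP)=e^{h+\delta}\big(\tau_\delta(P)-\vol(P)/Z_\delta\big).
\end{equation}
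We let $\delta\to0$ along a sequence for which $R_\delta m\to\nu$ and $R'_\delta m\to\nu'$ weakly, and we pass to subsequences freely. The total masses of $\nu$ and $\nu'$ are the limits of $A_\delta/Z_\delta$ and $B_\delta/Z_\delta$. In this subsection we assume $Z_\delta\to\infty$.

\begin{lemma}\label{equicontinuity}
In a box, let $F_\delta(x)=\int_{W_x}\chi\,d\tau_\delta$. For $m$-almost every $x_0\in Q$,
\[
\inf_V\ \limsup_{\delta\to0}\ \osc_VF_\delta=0,
\]
where $V$ ranges over the neighborhoods of $x_0$.
\end{lemma}

\begin{proof}
Let $\Sigma_x=W^s_{loc}(W_x)$. For fixed $y$, the points $x$ with $y\in\Sigma_x$ lie on the unstable plaques through a single stable plaque. That stable plaque has codimension one in a transversal to the unstable foliation, so these points form a set of zero volume. By Fubini's theorem, $(\nu+\nu')(\Sigma_{x_0})=0$ for $m$-almost every $x_0$.

Let $N$ be a closed neighborhood of $\Sigma_{x_0}$. Choose $t>0$ small, and then $V$ small. For $x\in V$, the graph $W_{x_0}+t\ez$ is above $W_x$, and the set $D$ between them satisfies $W^s_{loc}(D)\subset N$. Summing the inequality of Lemma \ref{stokes} over $n$ gives $\limsup\osc_VF_\delta\le C(\nu+\nu')(N)$, which is arbitrarily small.
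\end{proof}

\begin{lemma}\label{pure}
Suppose that $\nu'=0$ and that $f$ has a fully supported ergodic measure. Then $a_n\le Ce^{hn}$, and for every $r>0$
\begin{equation}\label{lower}
\liminf_{\delta\to0}\ \inf_{y\in M}\tau_\delta(W^u_r(y))>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be small. Since $B_\delta/Z_\delta\to0$, \eqref{harnack} gives $\tau_\delta(W^u_{r'}(x))\le\tau_\delta(W^u_r(y))+o(1)$, uniformly for $d(x,y)<r'$. Average this over $x$, and separately over $y$. By \eqref{fubini},
\begin{align}
c\int_{B(y,r'/2)}R_\delta\,dm&\le\tau_\delta(W^u_r(y))+o(1),\label{avg1}\\
\tau_\delta(W^u_{r'}(x))&\le C\int_{B(x,2r)}R_\delta\,dm+o(1).\label{avg2}
\end{align}
Let $K=\supp\nu$. It is not empty. It is invariant because $R_\delta=Z_\delta^{-1}+e^{-h-\delta}J^u\,R_\delta\circ f$ and $Z_\delta\to\infty$. By \eqref{avg2}, applied with arbitrarily small $r$, the $\tau_\delta$-mass of a compact piece of unstable leaf disjoint from $K$ tends to $0$. So by \eqref{avg1}, $W^u(y)$ meets $K$ for every $y$ near $K$. The backward orbit of such a $y$ converges to $K$. Some of these backward orbits accumulate everywhere, so $K=M$. Now \eqref{avg1} and compactness give \eqref{lower}.

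The set $f^n(W^u_2(x))$ contains at least $c\vol f^n(W^u_1(x))$ disjoint discs of radius $r$. By \eqref{lower} and \eqref{scaling}, for small $\delta$,
\[
c\vol f^n(W^u_1(x))\le\tau_\delta(f^nW^u_2(x))\le Ce^{(h+\delta)n}.
\]
Let $\delta\to0$ and use \eqref{fubini}.
\end{proof}

\begin{proposition}\label{margulis}
Let $\mu$ be an ergodic m.m.e.\ with $\lambda^c(\mu)\le0$, and suppose
\begin{equation}\label{nondegenerate}
\liminf_{\delta\to0}\int\tau_\delta(W^u_1(x))\,d\mu(x)>0 .
\end{equation}
Then some convex combinations $\tau_i$ of the $\tau_\delta$, with $\delta\to0$ as $i\to\infty$, converge vaguely on $\mu$-almost every unstable leaf to a measure $\tau$. It satisfies $\tau(fP)=e^h\tau(P)$, and the unstable conditional measures of $\mu$ are normalized restrictions of $\tau$.
\end{proposition}

\begin{proof}
Take $\xi$ from Theorem \ref{LY}. Replacing it by some $f^n\xi$, we may assume that $\xi(x)\supset W^u_1(x)$ outside a set of very small measure. The functions $t_\delta(x)=\tau_\delta(\xi(x))$ are then uniformly bounded, and their integrals stay away from $0$. By weak compactness in $L^2(\mu)$ and Mazur's lemma, suitable convex combinations converge almost everywhere to a function $t\not\equiv0$. Let $\tau_i$ be the corresponding combinations of measures. By \eqref{scaling},
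\begin{equation}\label{atoms}
\tau_i\big((f^{-j}\xi)(x)\big)\longrightarrow e^{-jh}\,t(f^jx)\qquad(j\in\Z).
\end{equation}
In particular $t\circ f\le e^ht$, so $t>0$ almost everywhere by ergodicity. Put
\[
p(x)=\frac{t(fx)}{e^h\,t(x)},\qquad\pi(x)=\mu^\xi_x\big((f^{-1}\xi)(x)\big).
\]
By \eqref{atoms} and Fatou's lemma, the values of $p$ on the atoms of $f^{-1}\xi$ of positive $\mu_x^\xi$-measure add up to at most $1$. Hence $\int p/\pi\,d\mu\le1$. A measurable coboundary that is bounded above has integral zero \cite[Proposition 2.2]{LS}, so $\int\log p\,d\mu=-h$. By Theorem \ref{LY}, also $\int\log\pi\,d\mu=-h$. Since $\log w\le w-1$, with equality only at $w=1$, we get $p=\pi$ almost everywhere.

Iterating, \eqref{atoms} says that $\tau_i(P)\to t(x)\mu^\xi_x(P)$ for $\mu_x^\xi$-almost every atom $P$ of $f^{-j}\xi$, for each $j\ge0$. The total masses converge, and the diameters of these atoms tend to $0$. So $\tau_i|_{\xi(x)}\to t(x)\mu^\xi_x$ weakly. The same applies to the partitions $f^n\xi$, whose atoms exhaust the leaf.
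\end{proof}

If $\mu$ is also SRB, Theorem \ref{LY} gives $\tau=\rho\vol$. On an invariant set $\Omega$ of full measure, the density satisfies
\begin{equation}\label{rho}
J^u\cdot\rho\circ f=e^h\rho,\qquad\rho(y)=\Delta(x,y)\rho(x)\ \text{ for }y\in W^u(x),\qquad0<\rho\le C .
\end{equation}
The upper bound comes from \eqref{scaling}.

\subsection{The case $\lambda^c(\mu)\le0$}

Let $\mu$ be as in Theorem \ref{thmA}, and SRB. Then $\int\log J^ud\mu=h$. In a foliation box the conditional densities of $\mu$ are bounded, so Jensen's inequality gives
\begin{equation}\label{jensen}
\int\vol f^n(W^u_1(x))\,d\mu(x)\ge c\int J^u_n\,d\mu\ge ce^{hn}.
\end{equation}
By \eqref{sobolev}, $Z_\delta\ge c/\delta$. So the previous subsection applies, to $f$ and to $f^{-1}$.

\begin{claim}
If $\nu\ne0$, then $\log J^u\sim h$.
\end{claim}

\begin{proof}
Take a small box centered at a point of $\supp\nu$. The functions $F_\delta$ are uniformly bounded, and $\liminf\int_QF_\delta\,dm>0$ by \eqref{fubini}. So $\limsup F_\delta(x_0)>0$ at some point $x_0$ that satisfies Lemma \ref{equicontinuity}. Along a subsequence, $F_\delta\ge c$ on a neighborhood $V$ of $x_0$. Since $\mu(V)>0$, condition \eqref{nondegenerate} holds, and we obtain $\rho$ as in \eqref{rho}. For $x\in\Omega\cap V$, the convex combinations of the $F_\delta(x)$ converge to
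\[
F(x)=\rho(x)\int_{W_x}\chi(y)\,\Delta(x,y)\,d\vol(y).
\]
The function $F$ is at least $c$ and has zero oscillation at $x_0$. The integral is a continuous positive function of $x$. So $\Phi=\log\rho$, restricted to $\Omega$, has zero oscillation at $x_0$. It solves $\log J^u-h=\Phi-\Phi\circ f$, and Lemma \ref{livsic} applies.
\end{proof}

\begin{claim}
$\nu\ne0$.
\end{claim}

\begin{proof}
Suppose $A_\delta/Z_\delta\to0$. By \eqref{duality}, Lemma \ref{pure} applies to $f^{-1}$. It gives $b_n\le Ce^{hn}$, hence $Z_\delta\le C/\delta$. We reach a contradiction by showing that
\begin{equation}\label{an}
a_n\ge ce^{hn}.
\end{equation}
If $\mu$ is a smooth volume, this is Jensen's inequality.

In general, \eqref{jensen} and $Z_\delta\le C/\delta$ give \eqref{nondegenerate}. So we have \eqref{rho}, and therefore
\begin{equation}\label{pointwise}
J^u_n(x)\ge c\rho(x)e^{hn}\qquad(x\in\Omega).
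\end{equation}
If $\lambda^c(\mu)<0$, the Pesin stable manifolds of the points of $\Omega$ fill a set of positive volume, by absolute continuity. At each point of this set $\inf_ne^{-hn}J^u_n>0$, because $\log J^u$ is H\"older. This gives \eqref{an}.

If $\lambda^c(\mu)=0$, then Proposition \ref{margulis} also applies to $f^{-1}$, thanks to \eqref{lower}. It shows that the stable conditional measures of $\mu$ have full support in their leaves. So do the unstable ones. Shrinking $\Omega$, we may assume that it is dense in $W^s(x)$ and in $W^u(x)$ for each $x\in\Omega$, and that $\log\rho$ satisfies \eqref{hopf} on it. For $x\in M$ let $\bar\rho(x)$ be the upper limit of $\rho|_\Omega$ at $x$. Let $y$ lie in $W^s_R(x)$ or $W^u_R(x)$. Any sequence in $\Omega$ tending to $x$ can be moved along leaves to a sequence in $\Omega$ tending to $y$, so $\bar\rho(y)\ge C_R^{-1}\bar\rho(x)$. By accessibility, $\bar\rho>0$ everywhere. By continuity of $J^u_n$, \eqref{pointwise} holds on all of $M$ with $\bar\rho$ in place of $\rho$. Integrating gives \eqref{an}.
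\end{proof}

\subsection{The case $\lambda^c(\mu)>0$}

Here the measurable solution comes from known results. By Ben Ovadia \cite{BO} and Buzzi, Crovisier and Sarig \cite{BCS}, there is an irreducible countable Markov shift with a H\"older semiconjugacy $\pi$ into $M$ that has the following properties. It is finite-to-one on an invariant set that carries all invariant probabilities. The measure $\mu$ has an ergodic lift $\hat\mu$. Every ergodic measure of the shift projects to a hyperbolic measure with the same entropy and with as many positive exponents as $\mu$.

Suppose $\mu$ is SRB. By Ruelle's inequality, $\hat\mu$ is an equilibrium state of $-\log J^{cu}\circ\pi$ with pressure $0$. It is also an equilibrium state of the zero potential, with pressure $h$. Bounded H\"older potentials with a common equilibrium state on such a shift are cohomologous up to the difference of their pressures \cite{BS}. Averaging the transfer function over the finite fibers of $\pi$, we get a measurable $\Phi$ with $\log J^{cu}-h=\Phi-\Phi\circ f$ almost everywhere.

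Let $D$ be a typical local Pesin unstable manifold. It has dimension $k+1$ and is transverse to $E^s$. So the local stable leaves through $D$ fill an open set $V$, with a continuous projection to $D$. By the backward version of \eqref{hopf}, $\Phi$ agrees Lebesgue almost everywhere on $D$ with a continuous function. Since $\mu$ is SRB and stable holonomies are absolutely continuous, $\mu$-almost every point of $V$ projects to a typical point of $D$. By \eqref{hopf}, $\Phi$ agrees $\mu$-almost everywhere on $V$ with a continuous function. Lemma \ref{livsic} now gives \eqref{cohomological}. This completes the proof of Theorem \ref{thmA}.\qed

\section{Proof of Theorem \ref{thmB}}\label{section.B}

In this section $m$ is invariant. Put $\Lambda^u=\int\log J^udm$ and $\Lambda^s=-\int\log J^sdm=\int\log J^{cu}dm$. If $m$ is ergodic, then $h_m(f)=\max(\Lambda^u,\Lambda^s)$. The next lemma is the reason why Theorem \ref{thmB} needs no accessibility.

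\begin{lemma}\label{su.sets}
If $m$ is ergodic, every non-empty closed invariant $su$-saturated set $K$ carries an invariant measure of entropy at least $h_m(f)$.
\end{lemma}

\begin{proof}
We may assume $K\ne M$, so $m(K)=0$. We will find an unstable disc $W\subset K$ with
\begin{equation}\label{growth.K}
\limsup\tfrac1n\log\vol f^n(W)\ge\Lambda^s .
\end{equation}
By Lemma \ref{counting}, $K$ then carries a measure of entropy at least $\Lambda^s$. The same argument for $f^{-1}$ gives $\Lambda^u$, and the lemma follows. To prove \eqref{growth.K} we may pass to a finite cover and an iterate, so that the three bundles have invariant orientations. It is still true that $\frac1n\log J^{cu}_n\to\Lambda^s$ almost everywhere.

No accessibility class in $K$ is open. So $K$ is laminated by $C^1$ hypersurfaces tangent to $E^s\oplus E^u$ (\cite[Proposition A.3]{RHU08} and \cite{D}). Since $K$ has empty interior, one of its plaques $\Sigma$ is isolated on one side. Take a box centered on $\Sigma$ in which $\Sigma=\{z=\kappa(u,s)\}$ and the isolated side is $\{z>\kappa\}$. The slope of $\kappa$ is $O(\eps)$. Orient $E^c$ by $dz$ and $E^u$ by $du=du_1\wedge\dots\wedge du_k$.

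Let $\beta$ be a smooth function that vanishes on $[r/2,\infty)$ and has $\beta'<0$ elsewhere. Define
\[
\zeta=\beta\Big(z+\frac{|u|^2+|s|^2}{r}\Big)\,du\qquad\text{on }\{z>\kappa,\ |u|^2+|s|^2\le r^2\},
\]
and $\zeta=0$ on the rest of $M$. This form is bounded, and it is smooth on $M\setminus K$. It is non-negative on oriented $k$-planes close to $E^u$. On an oriented $(k+1)$-plane close to $E^c\oplus E^u$, the kernel of $du$ is close to the $z$-axis. So on such a plane $d\zeta=\beta'\cdot(1+O(\eps))\,dz\wedge du\le0$.

Let $W\subset\Sigma$ be a much smaller unstable disc through the center of the box. Push its interior slightly in the direction $\ez$, keeping its boundary fixed, to get a disc $G$ that is $C^1$ close to $W$. Let $D$ be the $(k+1)$-disc swept out. For small $t>0$, the translate $D+t\ez$ is disjoint from $K$, and so are its iterates. By domination, the forward iterates of $G+t\ez$ and $D+t\ez$ remain almost tangent to $E^u$ and $E^c\oplus E^u$. Stokes' theorem gives
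\[
\int_{f^n(D+t\ez)}(-d\zeta)=\int_{f^n(W+t\ez)}\zeta-\int_{f^n(G+t\ez)}\zeta\le C\vol f^n(W+t\ez).
\]
Let $V$ be a small ball around an interior point of $D$, on which $-d\zeta$ is bounded below on these planes. Letting $t\to0$,
\[
\int_{D\cap f^{-n}V}J^{cu}_n\le C\vol f^n(W).
\]
Almost every point of a smaller concentric ball returns to that ball with positive frequency. By absolute continuity of the stable foliation, the points of a subset of $D$ of positive measure visit $V$ with positive lower frequency and satisfy $\frac1n\log J^{cu}_n\to\Lambda^s$. This proves \eqref{growth.K}.
\end{proof}

Suppose now that $m$ is the unique m.m.e. Then it is ergodic, and Lemma \ref{su.sets} shows that $f$ is $su$-minimal. We may assume $\lambda^c(m)\le0$. Theorem \ref{thmA} gives $\log J^u\sim h$.

If $\lambda^c(m)=0$, it also gives $\log J^s\sim-h$. Since $f$ preserves $m$, we have $\log(J^sJ^cJ^u)\sim0$. So alternative (1) holds.

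Suppose $\lambda^c(m)=-2\gamma<0$, and let $E_n=\{J^c_n\ge e^{-\gamma n}\}$. Then
\[
b_n\le e^{-\gamma n}a_n+\int_{E_n}J^{cu}_n\,dm .
\]
If the last term had growth rate $h$, Lemma \ref{counting} would give an m.m.e.\ with $\lambda^c\ge-\gamma$, against uniqueness. So $\limsup\frac1n\log b_n<h$.

Since $\log J^u\sim h$, there is a continuous $k$-form $\alpha$ with kernel $E^s\oplus E^c$ and $f^*\alpha=e^h\alpha$. Let $\eta'$ be a smooth form close to $\alpha$, and put $\eta'_n=e^{-hn}f^{n*}\eta'$. As in \eqref{forms},
\[
\|\eta'_n-\alpha\|_\infty\le C\|\eta'-\alpha\|_\infty,\qquad\|d\eta'_n\|_{L^1}\le C\|d\eta'\|_\infty\,e^{-hn}b_n\longrightarrow0 .
\]
So $\alpha$ is a uniform limit of forms whose differentials tend to $0$ in $L^1$. Hence $d\alpha=0$, and alternative (2) holds.\qed

\medskip

The volume can be an m.m.e.\ with $\lambda^c(m)\ne0$ without being the only one. This happens for perturbations of $A\times\mathrm{Id}$ on $\T^2\times S^1$ that keep one of the two invariant plane foliations containing the circle direction; see \cite{SW,RHTU}. We do not know the answer to the following.

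\begin{question}\label{question}
Let $f$ be a conservative $C^\infty$ partially hyperbolic diffeomorphism of a $3$-manifold whose fundamental group is not virtually solvable. If $h_m(f)=h_{top}(f)$, must $\lambda^c(m)$ vanish?
\end{question}

\section{Proof of the Main Theorem}\label{section.main}

Now $\dim M=3$ and $f$ is $C^\infty$. We use the following known results.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item[(a)] \cite{DLVY,LM} A volume preserving $C^\infty$ Anosov flow of a $3$-manifold whose volume has maximal entropy is $C^\infty$ conjugate to an algebraic flow.
\item[(b)] \cite{Fr,dlL} A $C^\infty$ Anosov diffeomorphism of a closed surface is topologically conjugate to an automorphism of $\T^2$. The conjugacy is $C^\infty$ if corresponding periodic orbits have the same eigenvalues.
\item[(c)] \cite{J} Given two transverse continuous foliations with uniformly $C^\infty$ leaves, a function that is uniformly $C^\infty$ along both is $C^\infty$, with uniform bounds.
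\item[(d)] \cite{LB} Two cohomologous nowhere zero smooth closed $1$-forms on a closed oriented $3$-manifold are isotopic.
\end{enumerate}
\end{theorem}

\subsection{Strategy}

Assume that $m$ is the unique m.m.e., and apply Theorem \ref{thmB}. Then pass to a finite cover and an iterate, so that the three bundles have invariant orientations. We keep the same notation. The conclusions of Theorem \ref{thmB} persist. The volume now has finitely many ergodic components, so continuous invariant functions are still constant.

In alternative (1) we show that the center bundle generates a smooth flow, which is either Anosov or periodic. The proof of smoothness follows the scheme of \cite{AVW}. The dichotomy is the one obtained in \cite{CPH} under the assumption that the three bundles are smooth. In alternative (2) we read the topology of $M$ off the closed form $\alpha$.

\subsection{The isometric center}

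In alternative (1) there are continuous vector fields $X^\sigma$ spanning $E^\sigma$ such that
\[
f_*X^u=e^hX^u,\qquad f_*X^c=X^c,\qquad f_*X^s=e^{-h}X^s .
\]
We measure lengths with the metric that makes them orthonormal. Since $Df$ is isometric on $E^c$, the bundles $E^c$, $E^s\oplus E^c$ and $E^c\oplus E^u$ integrate to invariant foliations \cite[Section 7]{RHU07}. Their leaves are uniformly $C^\infty$, by normal hyperbolicity of every order \cite{HPS}. Arclength is a uniformly $C^\infty$ parameter on unstable leaves, because its density is given by the infinite product $\Delta$. The same holds on stable leaves.

Let $\varphi_t$ be the unit speed flow along the center leaves. It is continuous and commutes with $f$.

\begin{claim}\label{centralizer}
Each $\varphi_t$ preserves the stable and unstable foliations. A homeomorphism that commutes with $f$ and is close enough to the identity equals $\varphi_\sigma$ for some small $\sigma$.
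\end{claim}

\begin{proof}
Let $y$ be close to $x$. There are a small $\sigma$ and a point $w$ in the local stable leaf of $\varphi_\sigma x$ such that $y$ is in the local unstable leaf of $w$. The forward orbits of $w$ and $x$ stay close. So if those of $y$ and $x$ stay close, then $y=w$. If they are asymptotic, then also $\sigma=0$. Thus stable leaves are the classes of forward asymptotic points, and $\varphi_t$ preserves this relation. Unstable leaves are treated in the same way.

If the full orbits of $x$ and $y$ stay close, we get $y=\varphi_\sigma x$. So a homeomorphism as in the statement has the form $x\mapsto\varphi_{\sigma(x)}x$. The function $\sigma$ is continuous and invariant, hence constant.
\end{proof}

\begin{claim}\label{affine}
There are $b,b'\in\R$ such that $\varphi_t$ multiplies unstable lengths by $e^{bt}$ and stable lengths by $e^{b't}$. Moreover $\varphi_t$ preserves $m$.
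\end{claim}

\begin{proof}
Let $m_0$ be an ergodic component of $m$. Both $m_0$ and $(\varphi_t)_*m_0$ have entropy $h$ and exponents $h,0,-h$. By Theorem \ref{LY}, their unstable conditional measures are normalized arclength. So $\varphi_t$ multiplies lengths by a constant on $m$-almost every unstable leaf, and by continuity on every unstable leaf. The factor is a continuous invariant function, so it depends only on $t$. It is continuous and multiplicative in $t$, so it equals $e^{bt}$. The same argument gives $b'$.

Two nearby points are joined by a center arc, a stable arc and an unstable arc whose total length is comparable to their distance. So $\varphi_t$ is bi-Lipschitz. It therefore permutes the absolutely continuous ergodic measures of $f$. There are finitely many, and by continuity in $t$ it fixes each one.
\end{proof}

\begin{claim}\label{smooth}
The flow $\varphi$ is $C^\infty$.
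\end{claim}

\begin{proof}
By Claim \ref{affine}, $\varphi_t$ is uniformly $C^\infty$ along stable and unstable leaves for $|t|\le1$. Let $L$ be a local center-unstable leaf, and let $\pi_L$ project $L$ along center leaves onto one of its unstable leaves. This map is constant on center leaves and equals some $\varphi_t$ on each unstable leaf. By Theorem \ref{known}(c), it is a $C^\infty$ submersion, uniformly in $L$.

Let $S$ be a small smooth disc transverse to $E^c$, and let $\pi$ be the projection onto $S$ along center leaves. On $L$ we have $\pi=(\pi_L|_{S\cap L})^{-1}\circ\pi_L$. So $\pi$ is uniformly $C^\infty$ along center-unstable leaves. By symmetry it is so along center-stable leaves, and in particular along stable leaves. By Theorem \ref{known}(c), $\pi$ is $C^\infty$. It is the identity on $S$, so $E^c=\ker D\pi$ is a $C^\infty$ bundle.

Locally, choose a smooth divergence free field $Y$ spanning $E^c$, with flow $Y^t$, and write $X^c=gY$. Since $\varphi$ preserves $m$, the continuous function $g$ is constant on center plaques. So $\varphi_t(x)=Y^{tg(x)}(x)$. It follows that $g$ is uniformly $C^\infty$ along stable and unstable leaves. Two more applications of Theorem \ref{known}(c) show that $g$ is $C^\infty$.
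\end{proof}

In the frame $(X^u,X^c,X^s)$, the derivative of $\varphi_t$ is the diagonal matrix with entries $e^{bt},1,e^{b't}$. Since $\varphi$ preserves volume, $b'=-b$.

Any diffeomorphism $g$ that preserves this frame is an isometry of a compact metric space. So it has arbitrarily large powers close to the identity. If $g$ commutes with $f$, Claim \ref{centralizer} gives
\begin{equation}\label{recurrence}
g^n=\varphi_\sigma\qquad\text{for some }n\ge1\text{ and }|\sigma|<1 .
\end{equation}

{\bf Case $b\ne0$.} The flow is Anosov, and its positive exponent is $|b|$ at every point. By Ruelle's inequality and Pesin's formula, $m$ has maximal entropy for it. By Theorem \ref{known}(a), the flow is smoothly conjugate to an algebraic one. The map $g=f\circ\varphi_{-h/b}$ preserves the frame. So \eqref{recurrence} shows that an iterate of $f$ is a time-$t$ map of $\varphi$. This is case (1) of the Main Theorem.

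{\bf Case $b=0$.} By \eqref{recurrence} with $g=\varphi_1$, the flow is periodic. It defines an effective smooth circle action. An element that fixes a point has derivative equal to the identity there. It preserves a smooth metric, so it is the identity. Thus the action is free, and $f$ is a rotation extension of a $C^\infty$ surface diffeomorphism $\bar f$.

The fields $X^u$ and $X^s$ descend to the surface. So $\bar f$ is an area preserving Anosov map with eigenvalues $e^{\pm nh}$ at all points of period $n$, and its topological entropy is $h$. Its linear model therefore has eigenvalues $e^{\pm h}$. Theorem \ref{known}(b) gives case (2) of the Main Theorem.

\begin{remark}
This subsection used only the three cohomological equations and ergodicity. By Corollary \ref{cor.conservative}, an accessible conservative $f$ with $h_m(f)=h_{top}(f)$ and $\lambda^c(m)=0$ falls into case (1) or (2) of the Main Theorem. In that situation uniqueness need not be assumed.
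\end{remark}

\subsection{The closed form}

In alternative (2), $\alpha$ is a nowhere zero continuous closed $1$-form, which we take positive on $E^u$. Write $\alpha=\alpha_1+dg$, with $\alpha_1$ smooth and closed and $g$ of class $C^1$. Subtracting a smooth approximation from $g$, we may assume that $\alpha_1$ is also positive on $E^u$.

\begin{claim}
$M=\T^3$, and the linear part $A$ of $f$ has the eigenvalue $e^h$ and two eigenvalues of modulus less than $1$.
\end{claim}

\begin{proof}
Following Tischler \cite{T}, approximate $\alpha_1$ by a closed form with rational periods. This gives a fibration of $M$ over the circle, with connected fibers transverse to $E^u$. The tangent bundle of a fiber is isomorphic to the restriction of $E^s\oplus E^c$, which is trivial. So the fibers are tori. Hence $\dim H^1(M,\R)\le3$, with equality only for $M=\T^3$.

The class of $\alpha$ is not zero, because a $C^1$ function on $M$ has a critical point. So $e^h$ is an eigenvalue of $f^*$ on $H^1(M,\R)$. For any smooth closed $1$-form $\omega$, Poincar\'e duality and \eqref{duality} give
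\[
\big\|[(f^{-n})^*\omega]\big\|\le C\int\|(f^{-n})^*\omega\|\,dm\le Cb_n .
\]
The growth rate of $b_n$ is less than $h$. So every eigenvalue of $f^*$ has modulus greater than $e^{-h}$. The product of all the moduli is $1$. Hence there are at least two eigenvalues besides $e^h$, and so exactly two. Their moduli exceed $e^{-h}$ and have product $e^{-h}$, so both are less than $1$.
\end{proof}

Choose a smooth field $Y$ close to the direction $E^u$, with $\alpha_1(Y)=1$ and $\alpha(Y)>0$. Its flow preserves $\alpha_1$. So the $C^1$ map $\Theta(x)=Y^{g(x)}(x)$ satisfies $\Theta^*\alpha_1=\alpha$. Its Jacobian is a positive multiple of $1+dg(Y)=\alpha(Y)$, and it is homotopic to the identity. So it is a diffeomorphism. By Theorem \ref{known}(d), after composing with a smooth diffeomorphism isotopic to the identity, we have $\Theta^*\ell=\alpha$ for a linear form $\ell$.

Write $\Theta f\Theta^{-1}(x)=Ax+\psi(x)$. Both this map and $A$ multiply $\ell$ by $e^h$. So $\ker\ell=E^s_A$ and $\ell\circ\psi$ is constant. Conjugating by a translation in the unstable direction of $A$ makes this constant zero. This is case (3) of the Main Theorem.

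\subsection{The converse}

Suppose $m$ is ergodic, and let $\hat f$ be a lift of an iterate of $f$ as in the statement. The lifted volume $\hat m$ has finitely many ergodic components. Every m.m.e.\ of $f$ lifts to an m.m.e.\ of $\hat f$. So it suffices to show that $\hat m$ is the unique m.m.e.\ of $\hat f$.

In cases (1) and (2), let $\varphi$ be the Anosov flow or the circle action. The density of $\hat m$ with respect to the natural volume of the model is continuous and invariant, so the two volumes coincide. In particular $\hat m$ is an m.m.e. By continuity, $\varphi$ fixes each ergodic component of $\hat m$. The joint action of $\hat f$ and $\varphi$ is ergodic, so $\hat m$ is ergodic for $\hat f$.

Let $\mu$ be any m.m.e.\ of $\hat f$. Average $(\varphi_\sigma)_*\mu$ over $\sigma\in[0,t]$ in case (1), and over the circle in case (2). The average is $\hat m$, because the algebraic flow and the linear map of $\T^2$ have a unique m.m.e. Since $\hat m$ is ergodic, almost all the measures averaged equal $\hat m$. Hence $\mu=\hat m$.

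In case (3), let $\lambda$ be the unstable eigenvalue of $A$. The map $\hat f$ multiplies a nowhere zero continuous $1$-form by $\lambda$. So $\log|\lambda|$ is a Lyapunov exponent almost everywhere, and $h_{\hat m}(\hat f)\ge\log|\lambda|=h_{top}(A)$. A partially hyperbolic diffeomorphism of $\T^3$ with hyperbolic linear part $A$ has topological entropy $h_{top}(A)$ and a unique m.m.e.\ (Ures \cite{U}, together with \cite{HP} for the pointwise definition). So this measure is $\hat m$. This proves the Main Theorem.\qed

\begin{thebibliography}{MMRU}

\bibitem[AM]{AM} S. Allout and K. Moghaddamfar, \emph{On partially hyperbolic diffeomorphisms in dimension three via a notion of autonomous dynamics}, arXiv:2110.01735.

\bibitem[AVW]{AVW} A. Avila, M. Viana and A. Wilkinson, \emph{Absolute continuity, Lyapunov exponents and rigidity I: geodesic flows}, J. Eur. Math. Soc. 17 (2015).

\bibitem[BO]{BO} S. Ben Ovadia, \emph{Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds}, J. Mod. Dyn. 13 (2018).

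\bibitem[BW]{BW} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).

\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem[BFT]{BFT} J. Buzzi, T. Fisher and A. Tahzibi, \emph{A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BS]{BS} J. Buzzi and O. Sarig, \emph{Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[BSYY]{BSYY} J. Buzzi, Y. Shi, F. Yang and J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.

\bibitem[CPH]{CPH} P. Carrasco, E. Pujals and F. Rodriguez Hertz, \emph{Classification of partially hyperbolic diffeomorphisms under some rigid conditions}, Ergodic Theory Dynam. Systems 41 (2021).

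\bibitem[DLVY]{DLVY} J. De Simoi, M. Leguil, K. Vinhage and Y. Yang, \emph{Entropy rigidity for 3D conservative Anosov flows and dispersing billiards}, Geom. Funct. Anal. 30 (2020).

\bibitem[D]{D} P. Didier, \emph{Stability of accessibility}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[FP]{FP} S. Fenley and R. Potrie, \emph{Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3}, arXiv:2510.15176.

\bibitem[Fo]{Fo} P. Foulon, \emph{Entropy rigidity of Anosov flows in dimension three}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[Fr]{Fr} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[GS]{GS} V. Gomes and B. Santiago, \emph{Rigidity for $u$-Gibbs measures admitting Margulis systems}, arXiv:2512.02307.

\bibitem[HP]{HP} A. Hammerlindl and R. Potrie, \emph{Pointwise partial hyperbolicity in three-dimensional nilmanifolds}, J. Lond. Math. Soc. 89 (2014).

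\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[H]{H} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps}, arXiv:2610.24647.

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[K]{K} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[KK]{KK} A. Katok and A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

\bibitem[LB]{LB} F. Laudenbach and S. Blank, \emph{Isotopie de formes ferm\'ees en dimension trois}, Invent. Math. 54 (1979).

\bibitem[L]{L} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"{\i}}, Publ. Math. IH\'ES 59 (1984).

\bibitem[LS]{LS} F. Ledrappier and J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).

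\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

\bibitem[LXZ]{LXZ} M. Leguil, D. Xu and J. Zhang, \emph{Extremal distributions of partially hyperbolic systems: the Lipschitz threshold}, arXiv:2604.01100.

\bibitem[dlL]{dlL} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

\bibitem[LM]{LM} R. de la Llave and R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems IV}, Comm. Math. Phys. 116 (1988).

\bibitem[MMRU]{MMRU} F. Micena, R. Moore, J. Rodriguez Hertz and R. Ures, \emph{Measures of maximal entropy that are SRB}, arXiv:2404.05645.

\bibitem[O]{O} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint (2026), github.com/openai/math.

\bibitem[P]{P} S. J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. 136 (1976).

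\bibitem[RHTU]{RHTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures, \emph{Maximizing measures for partially hyperbolic systems with compact center leaves}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[RHU1]{RHU07} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A survey of partially hyperbolic dynamics}, Fields Inst. Commun. 51 (2007).

\bibitem[RHU2]{RHU08} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008).

\bibitem[SW]{SW} M. Shub and A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000).

\bibitem[T]{T} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).

\bibitem[U]{U} R. Ures, \emph{Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part}, Proc. Amer. Math. Soc. 140 (2012).

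\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem[Wi]{Wi} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013).

\bibitem[Z]{Z} Y. Zang, \emph{Unstable entropy and volume growth for partially hyperbolic diffeomorphisms}, arXiv:2611.13682.

\end{thebibliography}
\end{document}
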